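\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cfl}{{\sc Cfl}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Et}{\widetilde{\mathbb{E}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title{A square-root threshold for semidefinite relaxations of\\ Capacitated Facility Location}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For metric capacitated facility location (\cfl) with $n$ facilities and $m$ clients, the integrality gap of the natural LP remains unbounded after $\Omega(n)$ rounds of the Lov\'asz-Schrijver or the Sherali-Adams procedure. We show that semidefinite programming has a different threshold.

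The Lasserre hierarchy reaches gap $9.1$ at level $O(\sqrt{n\log(nm)})$. This is optimal: when $m$ lies between a fixed power of $n$ and an exponential in $n$, the gap is $m^{\Omega(1)}$ at a small constant fraction of that level. A sparse part of the hierarchy, of size $m\exp(O(\sqrt{n\log(nm)}))$, already achieves the constant gap.

We also show that no semidefinite formulation is much smaller. Gap $m^{c}$, for a constant $c>0$, requires size $\exp(\Omega(\sqrt{n\log m/\log(2n/\log m)}))$, even for uniform capacities and two-point metrics. With polynomially many clients, the least size of a bounded-gap formulation thus lies between $\exp(\Omega(\sqrt n))$ and $\exp(O(\sqrt{n\log n}))$.
\end{abstract}

\section{Introduction}

An instance of {\em metric capacitated facility location} (\cfl) consists of a set $F$ of $n$ facilities and a set $C$ of $m$ clients. Facility $i$ has an opening cost $f_i\ge0$ and can serve at most $u_i$ clients. Serving $j$ from $i$ costs $c_{ij}\ge0$, where $c_{ij}\le c_{ij'}+c_{i'j'}+c_{i'j}$. We must open some facilities and assign all clients to them at minimum total cost. The problem is {\em uniform} when all capacities are equal.

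Local search approximates \cfl\ within a constant factor \cite{BGG}, but the natural LP has unbounded integrality gap. Kolliopoulos and Moysoglou \cite{KM} proved that the gap is still $\Omega(n)$ after $\Omega(n)$ rounds of the Lov\'asz-Schrijver procedure, on an instance with $\Theta(n^4)$ clients. Their bound also holds for the mixed semidefinite procedure LS$_+$. They later extended it to the Sherali-Adams hierarchy \cite{KMsa}. They also proved exponential size bounds for LPs in the natural variables \cite{KMnat} and for mixed product relaxations \cite{KMprod}. Each of these results concerns a restricted family of relaxations.

In the other direction, An, Singh and Svensson \cite{ASS} found a relaxation with constant gap, and Kao \cite{Kao} bounded that gap by $9.093$. This relaxation contains a flow network for every partial assignment of clients, so its size is exponential.

These results are consistent with a bounded gap requiring linearly many levels and exponential size. We show that for semidefinite relaxations the exponent of $n$ is $1/2$ on both counts.

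\subsection{Our results}

As in \cite{KM}, the feasible region of a relaxation depends on the facilities, the clients and the capacities, and costs enter only through the objective. Definitions are in Section~\ref{sec:prel}. Logarithms are binary. Our first result is positive.

\begin{theorem}\label{thm:upper}
For all $n\ge2$, all $m$ and all capacities, the Lasserre relaxation of the natural LP has integrality gap at most $9.1$ at level $O(\sqrt{n\log(nm)})$. A subset of its constraints forms a semidefinite formulation of size $m\exp(O(\sqrt{n\log(nm)}))$ with the same guarantee.
\end{theorem}

The number of levels cannot be reduced. The instance of \cite{KM}, with a larger capacity, shows this.

\begin{theorem}\label{thm:level}
There is a constant $c>0$ with the following property. Let $n$ be large and let $U$ be a multiple of $n$ with $n^8\le U\le2^n$. There is a uniform instance with $2n$ facilities and $nU+1$ clients on which level $\lfloor c\sqrt{n\log U}\rfloor$ of the Lasserre hierarchy has gap at least $\sqrt U$.
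\end{theorem}

Our last result applies to every semidefinite formulation, and hence to every linear one.

\begin{theorem}\label{thm:size}
There are constants $c,K>0$ with the following property. Let $n$ be large and $n^K\le m\le2^n$. There is a uniform \cfl\ system with at most $n$ facilities and at most $m$ clients for which every semidefinite formulation with gap at most $m^c$ has size at least
\[
\exp\left(c\sqrt{\frac{n\log m}{\log(2n/\log m)}}\right).
\]
This holds even if the gap is only required on two-point metrics with opening costs in $\{0,1\}$.
\end{theorem}

Theorems~\ref{thm:upper} and \ref{thm:level} determine the Lasserre level up to a constant factor. Theorems~\ref{thm:upper} and \ref{thm:size} determine the logarithm of the optimal size up to a factor $O(\sqrt{\log(2n/\log m)})$, for every gap between $9.1$ and $m^c$. We have not been able to remove this last factor.

\subsection{Other related work}

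Minimum Knapsack is a special case of \cfl. Its knapsack-cover inequalities can be approximated by an LP of quasipolynomial size \cite{BFHS}. For the single constraint $\sum_iy_i\ge\theta$ with $0<\theta\le1/2$, the sum-of-squares rank is $\Omega(\min\{n,\sqrt{n\log(1/\theta)}\})$ \cite{Kur} and $O(\sqrt n\log(1/\theta))$ \cite{KPW}; see also \cite{KSZ}. Theorem~\ref{thm:level} adapts the argument of \cite{Kur} to the assignment variables.

The polynomials behind Theorem~\ref{thm:upper} come from quantum search, which was used to bound positive semidefinite rank in \cite{KLW}. The dependence on the error is that of \cite{BCWZ}. Our amplification step follows Sherstov's robust polynomials \cite{She2}, and the use of walks to save a logarithm follows \cite{AA,Sze}. We need the properties of these polynomials to have small sum-of-squares proofs, which pointwise bounds do not provide.

Lee, Raghavendra and Steurer \cite{LRS} proved the first superpolynomial bounds for general semidefinite formulations of explicit problems, by approximating one factor of the slack matrix with a low-degree square. Kothari and Lin \cite{KL} obtained nearly exponential bounds for constraint satisfaction by factoring a smoothed version of that factor. Exponential bounds for matching and other problems appear in \cite{OAI,BI}. Section~\ref{sec:roots} belongs to this line of work. We prove the statement we need there and claim no priority for that kind of smoothing. We also use the index gadget of \cite{She1} and adapt the expansion argument of Grigoriev and Schoenebeck \cite{Gri,Sch} to integer flows.

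\bigskip
Section~\ref{sec:prel} contains definitions. Theorems~\ref{thm:upper} and \ref{thm:level} are proved in Sections~\ref{sec:upper} and \ref{sec:level}. Section~\ref{sec:roots} develops the factorization tool for Theorem~\ref{thm:size}, whose proof is in Section~\ref{sec:size}. Section~\ref{sec:disc} discusses what remains open.

\section{Preliminaries}\label{sec:prel}

A {\em system} consists of $F$, $C$ and integer capacities with $\sum_iu_i\ge m$. An {\em instance} adds the costs. Capacities above $m$ can be lowered to $m$. The natural LP has opening variables $y_i$ and assignment variables $x_{ij}$. It requires each of the following {\em slacks} to be nonnegative:
\[
1,\quad y_i,\quad 1-y_i,\quad x_{ij},\quad y_i-x_{ij},\quad u_iy_i-\sum_jx_{ij},\quad \pm\Bigl(1-\sum_ix_{ij}\Bigr).
\]
Its $0$-$1$ points are the {\em solutions}.

\begin{definition}
A {\em semidefinite formulation of size $r$} is a set $\cK$ that contains all solutions and is an affine image of an affine section of the cone of positive semidefinite (psd) matrices of order $r$. It has {\em gap at most $\rho$} if, for every instance, each point of $\cK$ costs at least $\mathrm{OPT}/\rho$.
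\end{definition}

Polynomials are taken modulo $y_i^2=y_i$ and $x_{ij}^2=x_{ij}$. Let $\cA$ be a linear space of polynomials that contains $1$. Let $\cK(\cA)$ be the set of points $(\Et y,\Et x)$, where $\Et$ ranges over the linear functionals with
\[
\Et1=1,\qquad \Et[\ell g^2]\ge0\quad\text{for every slack $\ell$ and every $g\in\cA$.}
\]
This is a formulation of size $O(nm\dim\cA)$. {\em Level $d$ of the Lasserre hierarchy} \cite{Las} is the case in which $\cA$ consists of all polynomials of degree at most $d$.

\begin{fact}[{\cite{GPT}, \cite[Corollary 6.8]{FGPRT}}]\label{fact:factor}
Let finitely many affine functions $\ell_\alpha$ be nonnegative on a formulation of size $r$, and at most $M$ on all solutions $\omega$. Then $\ell_\alpha(\omega)=\Tr(P_\alpha Q_\omega)$ for psd matrices of order $r+1$ with $P_\alpha\preceq I$ and $\Tr Q_\omega\le(r+1)^2M$.
\end{fact}

\begin{fact}[see \cite{HLW}]\label{fact:exp}
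There is a constant $K_0\ge1$ such that for every $\nu$ some graph on $\nu$ vertices has maximum degree at most $K_0$ and a Laplacian $\Lambda$ satisfying $\frac1\nu\sum_{i,j}(v_i-v_j)^2\le K_0\,v^T\Lambda v$ for all $v$. In particular, a set $S$ of at most $\nu/2$ vertices has at least $|S|/K_0$ boundary edges.
\end{fact}

We use symmetrization in its usual form. Suppose Boolean variables are split into classes and a polynomial has degree $d_j$ in class $j$. Its average over the inputs with $n_j$ ones in each class $j$ is a polynomial of degree at most $d_j$ in $n_j$.

\begin{lemma}\label{lem:interp}
Let $1\le d\le R$ be integers and $|t|\le1$. There is $\nu\in\mathbb R^{\{0,\dots,R\}}$ with $\|\nu\|_1\le \exp(O(1+d^2/R))$ such that $p(t)=p(0)+t\sum_v\nu(v)p(v)$ for all polynomials $p$ of degree at most $d$.
\end{lemma}

\begin{proof}
Suppose $|p|\le1$ on $\{0,\dots,R\}$. Coppersmith and Rivlin \cite{CR} show that $|p|\le\exp(O(1+d^2/R))$ on $[0,R]$. By Markov's inequality $p'$ obeys a bound of the same form. Extending it to $[-1,0]$ costs at most the Chebyshev value $T_d(1+2/R)\le\exp(2d/\sqrt R)$. So the functional $p\mapsto(p(t)-p(0))/t$ has the required norm, and the Hahn-Banach theorem gives $\nu$.
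\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

We first construct polynomials that provably behave like the indicator that a given set contains no open facility. We then use them to derive the constraints of \cite{ASS} with a small error. Finally we remove the error.

\subsection{Existence of search polynomials}

Let $k=\lceil K\log(nm)\rceil$ for a large constant $K$, and suppose for now that $k\le n$. Split $F$ into $k$ blocks of size at most $2n/k$. Put $d_0=\lceil\sqrt{n/k}\rceil$ and place a graph from Fact~\ref{fact:exp} on each block. A {\em piece} is a connected subset of a block, and its {\em weight} is its size plus $d_0$. Let $\cA_d$ be spanned by the monomials $\prod_{i\in I}y_i$ for which $I$ lies in a union of pieces of total weight at most $d$. Then $\cA_d\cA_{d'}\subseteq\cA_{d+d'}$, and members of $\cA_d$ have degree at most $d$.

When $d=O(kd_0)$ there are $O(k)$ pieces. One root for each can be chosen in $(2n/k)^{O(k)}$ ways in all. Given the roots, there are $2^{O(d)}$ choices for the pieces and for $I$. Hence $\dim\cA_d\le\exp(O(\sqrt{nk}))$.

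Write $g\succeq h$ {\em in weight $d$} if $g-h$ is a sum of squares of members of $\cA_d$. Write $\|g\|\le a$ in weight $d$ if $g\in\cA_d$ and $g^2\preceq a^2$. Weights add under multiplication. The bound $\|\cdot\|$ is subadditive and submultiplicative, by the identities
\begin{align*}
(a+b)^2-(g+h)^2&=\tfrac{a+b}{a}(a^2-g^2)+\tfrac{a+b}{b}(b^2-h^2)+\tfrac{(bg-ah)^2}{ab},\\
a^2b^2-g^2h^2&=b^2(a^2-g^2)+g^2(b^2-h^2).
\end{align*}
Moreover $\|g\|\le a$ implies $\pm g\preceq a$, since $2a(a\mp g)=(a\mp g)^2+a^2-g^2$. Conversely, $0\preceq g\preceq a$ implies $\|g\|\le a$ in twice the weight.

\begin{lemma}\label{lem:block}
Let $A$ be a subset of a block and $t=\sum_{i\in A}y_i$. There are $p$ and $W$ with $p=1-tW$ such that, in weight $O(d_0)$,
\[
p\succeq0,\qquad 0\preceq W\preceq O(n^2),\qquad y_ip\preceq y_i/64\quad(i\in A).
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the size of the block and $\mathbf e$ the all-ones vector scaled to length one. Let $H$ be the Laplacian of the block with $y_i$ added to the $i$th diagonal entry for each $i\in A$. Put $\Delta=2K_0+1$ and $K_1=2K_0$. Every vector $v$ with entries in $\cA_{O(d_0)}$ satisfies
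\begin{equation}\label{eq:forms}
0\preceq v^THv\preceq\Delta|v|^2,\qquad \frac t\nu|v|^2\preceq K_1v^THv .
\end{equation}
For the last relation, multiply $|v|^2/\nu\preceq2v_i^2+\frac2\nu\sum_j(v_i-v_j)^2$ by $y_i$, sum over $i\in A$, and apply Fact~\ref{fact:exp}. Since $y_it\succeq y_i$ for $i\in A$, we also get $y_iv^THv\succeq ay_i|v|^2$, where $a=1/(K_1\nu)$.

A univariate polynomial $\tau$ that is nonnegative on $[a',\Delta]$ is a sum of terms $\sigma^2$, $(x-a')\sigma^2$ and $(\Delta-x)\sigma^2$ with $\deg\sigma\le\deg\tau$, by the Markov-Luk\'acs theorem. Each monomial in an entry of $\sigma(H)\mathbf e$ is supported on a walk of length at most $\deg\sigma$. So when $\deg\tau=O(d_0)$ we have:
\begin{itemize}
\item $\mathbf e^T\tau(H)\mathbf e\succeq0$ if $\tau\ge0$ on $[0,\Delta]$;
\item $y_i\mathbf e^T\tau(H)\mathbf e\succeq0$ for $i\in A$ if $\tau\ge0$ on $[a,\Delta]$.
\end{itemize}

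Apply Jackson's theorem on $[-\sqrt\Delta,\sqrt\Delta]$ to the function $x/\sqrt a$ clipped to $[-1,1]$. Take the odd part of the approximant, rescale it slightly, and write it as $xs(x^2)$. This gives $s$ of degree $O(d_0)$ with $xs(x)^2\le1$ on $[0,\Delta]$ and $xs(x)^2\ge1/2$ on $[a,\Delta]$. By Markov's inequality, $s^2=O(n^2)$ on $[0,\Delta]$.

Set $v=s(H)\mathbf e$, $h=v^THv$ and $w=t|v|^2/(K_1\nu)$. Then $0\preceq w\preceq h\preceq1$, and $y_ih\succeq y_i/2$ for $i\in A$. Since $\mathbf e^TH\mathbf e=t/\nu$,
\[
K_1w=(\mathbf e^TH\mathbf e)\,(\mathbf e^Ts(H)^2\mathbf e)\succeq(\mathbf e^TH\mathbf e)\,(\mathbf e^THs(H)^4\mathbf e)\succeq h^2 .
\]
The last step is Cauchy-Schwarz for the form $H$, which Lagrange's identity turns into a sum of squares. Thus $y_iw\succeq y_i/(4K_1)$. Choose a constant $J$ with $(1-\frac1{4K_1})^J\le\frac1{64}$, and take $p=(1-w)^J$ and $W=\frac{|v|^2}{K_1\nu}\sum_{j<J}(1-w)^j$.
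\end{proof}

\begin{lemma}\label{lem:search}
There are $d=O(\sqrt{nk})$, $\delta=n^{O(1)}4^{-k}$ and polynomials $P_A\in\cA_d$, for $A\subseteq F$, with $P_\emptyset=1$ such that, in weight $d$:
\begin{enumerate}
\item[(i)] $-\delta\preceq P_B\preceq P_A+\delta$ whenever $A\subseteq B$;
\item[(ii)] $y_iP_A\preceq\delta$ for $i\in A$;
\item[(iii)] $1-P_A\preceq\sum_{i\in A}y_i+\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p_b=1-t_bW_b$ be given by Lemma~\ref{lem:block} for the part of $A$ in block $b$. Define $r_{b,0}=p_b$, and $r_{b,j}=-p_b^j(1-p_b)$ for $j\ge1$. We have
\[
0\preceq p_b^j(1-p_b)=W_bt_bp_b^j\preceq64^{-j}(1-p_b)\preceq64^{-j}.
\]
So $\|r_{b,j}\|\le64^{-j}$ in weight $O((j+1)d_0)$. Also $\sum_{j\le J}r_{b,j}=p_b^{J+1}$. Set
\[
P_A=\sum_{j_1+\dots+j_k\le k}\ \prod_{b=1}^kr_{b,j_b}.
\]
There are at most $4^k$ terms, and everything below has weight $O(kd_0)$.

Let $i\in A$ lie in block $b$, and sum over $j_b$ first. If the other indices add up to $s$, the factor of block $b$ becomes $p_b^{k-s+1}$, and $\|y_ip_b^{k-s+1}\|\le64^{-(k-s)}$. Therefore $\|y_iP_A\|\le4^k64^{-k}=16^{-k}$, which proves (ii).

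Telescope $1-\prod_bp_b$ as $\sum_b(1-p_b)\prod_{b'<b}p_{b'}$. Then every term of $1-P_A$ contains a factor $1-p_b=t_bW_b$, and its other factors have norm at most $1$. Hence
\[
1-P_A=\sum_{i\in A}y_iq_i,\qquad\|q_i\|\le n^{O(1)}4^k .
\]
Write $g\approx h$ if $\|g-h\|\le n^{O(1)}4^{-k}$. The two estimates give $P_B(1-P_A)\approx0$ for $A\subseteq B$. So $P_B\approx P_B^2$ and $P_A-P_B\approx(P_A-P_B)^2$, which proves (i).

For $A=A'\cup\{i\}$, the same estimates and $y_i(1-y_i)=0$ give
\[
(1-y_i)(P_{A'}-P_A)=(1-y_i)\bigl(P_{A'}(1-P_A)-P_A(1-P_{A'})\bigr)\approx0 .
\]
Thus $P_{A'}-P_A\approx y_iP_{A'}$, and $y_iP_{A'}\preceq y_i+\delta$ by (i). Summing along a chain from $\emptyset$ to $A$ and enlarging $\delta$ proves (iii).
\end{proof}

If $k>n$, let $\cA_d$ consist of all polynomials in $y$ and take $P_A=\prod_{i\in A}(1-y_i)$. The lemma then holds with $\delta=0$, and the bounds on degree and dimension are unchanged.

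\subsection{Derivation of the flow constraints}

We recall the relaxation of \cite{ASS}. Let $g\in\{0,1\}^{F\times C}$ assign some clients within the capacities. Let $g_i=\sum_jg_{ij}$ and let $D$ be the set of unassigned clients. The associated network has the following arcs.
\begin{center}
\begin{tabular}{l|cccc}
arc & $(j,i)$ & $(i,j)$ & $(i,\bar\imath)$ & $(\bar\imath,\bar\jmath)$, $j\in D$\\ \hline
capacity & $x_{ij}$ & $g_{ij}$ & $(u_i-g_i)y_i$ & $y_i$
\end{tabular}
\end{center}
Call a nonnegative vector $(y,x)$ {\em routable} if, for every $g$, one unit can be sent simultaneously from each $j\in D$ to $\bar\jmath$.

\begin{theorem}[\cite{ASS,Kao}]\label{thm:mfn}
Every routable vector with entries in $[0,1]$ costs at least $\mathrm{OPT}/\gamma$, where $\gamma=(10+\sqrt{67})/2<9.093$.
\end{theorem}

\begin{lemma}\label{lem:route}
Let $\eta=10^{-5}/((n+1)(m+1))$. Adding $\eta$ to every coordinate of a point of $\cK(\cA_d)$ gives a routable vector.
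\end{lemma}

\begin{proof}
Fix $g$ and give the four kinds of arcs nonnegative lengths $\lambda_{ji},\lambda_{ij},z_i,w_{ij}$. Let $\pi_j$ be the distance from $j$ to $\bar\jmath$. By LP duality it suffices to show that $\sum_{j\in D}\pi_j$ is at most the sum over the arcs of length times capacity. We may assume $\max_{j\in D}\pi_j=1$. For $v\in F\cup C$ define
\[
A(v,t)=\{i:\dist(v,i)+z_i\le t\},\qquad \alpha_v=\int_0^1P_{A(v,t)}\,dt .
\]
Lemma~\ref{lem:search} gives the following relations, each up to an additive $O(\delta)$.
\begin{itemize}
\item $\alpha_v\succeq0$.
\item $\alpha_v\preceq\lambda+\alpha_{v'}$ for an arc $(v,v')$ of length $\lambda$ within $F\cup C$, because $A(v',t)\subseteq A(v,t+\lambda)$.
\item $y_i\alpha_i\preceq z_iy_i$, because $i\in A(i,t)$ for $t\ge z_i$.
\item $\alpha_j\succeq\pi_j-\sum_iw_{ij}y_i$ for $j\in D$. Here we integrate (iii) over $[0,\pi_j]$ and note that $i\in A(j,t)$ forces $t\ge\pi_j-w_{ij}$.
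\end{itemize}
Now apply $\Et$ to the identity
\begin{align*}
\sum_{j\in D}\alpha_j={}&\sum_{i,j}x_{ij}(\alpha_j-\alpha_i)+\sum_{i,j}g_{ij}(\alpha_i-\alpha_j)+\sum_j\alpha_j\Bigl(1-\sum_ix_{ij}\Bigr)\\
&+\sum_i\alpha_i\Bigl[(u_i-g_i)y_i-\Bigl(u_iy_i-\sum_jx_{ij}\Bigr)-g_i(1-y_i)\Bigr].
\end{align*}
The third sum vanishes under $\Et$, since $\alpha_j$ is a difference of squares. Every other term is a nonnegative multiple of a slack times a polynomial that we have just bounded. We obtain
\[
\sum_{j\in D}\pi_j\le\sum_{i,j}(\lambda_{ji}\Et x_{ij}+\lambda_{ij}g_{ij})+\sum_i\Bigl(z_i(u_i-g_i)+\sum_{j\in D}w_{ij}\Bigr)\Et y_i+O(\delta nm).
\]
Take $j\in D$ with $\pi_j=1$, and a facility $i$ with $g_i<u_i$. Adding $\eta$ to all coordinates raises the right side by at least $\eta(\lambda_{ji}+z_i+w_{ij})\ge\eta$. For large $K$ this exceeds the error term.
\end{proof}

\subsection{Proof of the bounded integrality gap}

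Let $(y,x)\in\cK(\cA_d)$. Truncate all costs at $\mathrm{OPT}$. Add a facility $0$ of capacity $m$ whose opening and connection costs all equal $\mathrm{OPT}$. The new instance is metric and has the same optimum. Replace each coordinate $a$ of $(y,x)$ by $(a+\eta)/(1+\eta)$, and set $y_0=x_{0j}=\eta$.

The new vector is routable. Given a partial assignment, apply Lemma~\ref{lem:route} to its restriction to $F$. Keep only the commodities that are needed and scale their flow by $1/(1+\eta)$. Send the rest of each commodity directly through facility $0$. This is possible because $m-g_0\ge|D|$.

The new vector costs at most $10^{-5}\,\mathrm{OPT}$ more than $(y,x)$. By Theorem~\ref{thm:mfn}, the cost of $(y,x)$ is at least $(1/\gamma-10^{-5})\mathrm{OPT}\ge\mathrm{OPT}/9.1$. Finally, $\cK(\cA_d)$ has the claimed size, and its constraints are among those of level $d$. This proves Theorem~\ref{thm:upper}.

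\section{Proof of Theorem~\ref{thm:level}}\label{sec:level}

Take $n$ cheap facilities of cost $0$ and $n$ costly facilities of cost $1$, all of capacity $U$. There are $nU+1$ clients and all distances are zero. The optimum is $1$.

Put $w=U/n$ and fix a cheap facility $i_0$. For $0\le a\le n$ define a random $0$-$1$ point as follows. Open all cheap facilities and $a$ random costly ones. Give load $U$ to each open costly facility and load $U-aw$ to each cheap one, with one more client at $i_0$. Assign the clients uniformly at random subject to these loads. Every constraint holds except the capacity constraint of $i_0$, whose slack is $aw-1$.

Let $g$ have degree at most $d=\lfloor c\sqrt{n\log U}\rfloor$. Given the open set, the expectation of a monomial in $j$ assignment variables is a polynomial of degree at most $j$ in the loads. The loads are affine in $y$. So $s(a)=\E[g^2\mid a]$ is a polynomial of degree at most $2d$. Lemma~\ref{lem:interp}, applied to $s(\cdot+1)$ at $t=-1$, gives
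\[
s(0)\le\kappa\sum_{a=1}^ns(a),\qquad\text{where }\kappa=O(U^{1/10})\text{ if $c$ is small.}
\]
Let $a$ take each of the values $1,\dots,n$ with probability $\kappa/(w-1)$, and let $a=0$ otherwise. Then $\E[(aw-1)g^2]\ge0$, so this expectation is feasible at level $d$. Its cost is $O(\kappa n^3/U)\le U^{-1/2}$. This proves Theorem~\ref{thm:level}.

\section{Square Roots of Averaged Factors}\label{sec:roots}

In this section we show that suitable averages of a psd-valued function have square roots of low degree, up to an exponentially small error. Matrices may be complex. Finite sets carry the uniform distribution unless another is specified.

\begin{definition}
A {\em gadget} on a finite set $\Omega$ consists of a finite set of {\em pointers} $s$, a finite abelian group $Z$ of {\em symbols} $z$, and a distribution on $\Omega$ for each pair $(s,z)$. For a function $A$ on $\Omega$, let $A_{s,z}$ be its mean under that distribution. Let $T_z$ be the operator between $L^2$ spaces that maps $A$ to the function $s\mapsto A_{s,z}$.

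In the {\em index gadget on $q$ bits}, $\Omega=\{0,1\}^q$, the pointer is an index $s$, and $o\in\Omega$ is uniform subject to $o_s=z$.
\end{definition}

For $1<p\le2$ and a random psd matrix $A$, put $H_p(A)=\E\Tr A^p-\Tr(\E A)^p$. Chen and Tropp \cite{CT} proved that $H_p$ is subadditive: if $A$ is a function of independent $X_1,X_2$, then $H_p(A)\le\E H_p(A\mid X_1)+\E H_p(A\mid X_2)$. Combine this with $H_p(A)=H_p(\E[A\mid X_i])+\E H_p(A\mid X_i)$ and use induction. For independent $X_1,\dots,X_q$ we get
\begin{equation}\label{eq:super}
\sum_iH_p(\E[A\mid X_i])\le H_p(A).
\end{equation}

\begin{lemma}\label{lem:step}
Let $A$ be a random psd matrix, $\bar A=\E A$ and $S=\bar A-(\E A^{1/2})^2$. For $\lambda\ge1$,
\[
\Tr(\bar A+(\lambda-1)S)^p\le\Tr\bar A^p+\frac{2\lambda^2}{p-1}H_p(A).
\]
\end{lemma}

\begin{proof}
We have $0\preceq S\preceq\bar A$ and $S\preceq\E(A^{1/2}-\bar A^{1/2})^2$. The map $X\mapsto\Tr X^p$ is convex and $X\mapsto X^{p-1}$ is operator monotone. Hence the left side exceeds $\Tr\bar A^p$ by at most
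\[
p\lambda^{p-1}(\lambda-1)\Tr(\bar A^{p-1}S)\le2\lambda^2\,\E\Tr\bigl(\bar A^{p-1}(A^{1/2}-\bar A^{1/2})^2\bigr).
\]
For $a\ge0$ we have $a^p-1-p(a-1)\ge(p-1)(a\ln a-a+1)\ge(p-1)(\sqrt a-1)^2$. By homogeneity,
\[
(p-1)\,b^{p-1}(\sqrt a-\sqrt b)^2\le a^p-b^p-pb^{p-1}(a-b).
\]
Apply this to each eigenvalue $a$ of $A$ and each eigenvalue $b$ of $\bar A$. Weight it by the squared modulus of the inner product of the two eigenvectors, sum, and take expectations. The linear term vanishes and the right side becomes $H_p(A)$.
\end{proof}

Now take $k$ gadgets, used independently on a product $\Omega_1\times\dots\times\Omega_k$. For a character $\chi$ of $Z_1\times\dots\times Z_k$, let $|\chi|$ be its number of nontrivial components. For a function $B$ of the symbols, let $B^{>D}$ be the part of its Fourier expansion with $|\chi|>D$.

\begin{lemma}\label{lem:roots}
Let $Q$ be a function on the product whose values are psd matrices of order $r$ and trace at most $R$. In each case below there are matrix-valued functions $B_s$ with $B_s(z)B_s(z)^*=Q_{s,z}$ that satisfy the stated bound for every $D$.
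\begin{enumerate}
\item[(a)] Suppose $\lambda^{1/4}\ge k\max_i|Z_i|\ge2$, and every gadget has $\|T_z\|\le1$ and $\|T_z-T_{z'}\|^2\le1/(2k\lambda^2)$ for all $z,z'$. Then $\E_s\|B_s^{>D}(z)\|_F^2\le3rR\lambda^{-D/2}$ for every $z$.
\item[(b)] Suppose all gadgets are index gadgets on $q\ge16$ bits. Then $\E_{s,z}\|B_s^{>D}(z)\|_F^2\le rR\,2^{-D/2}\exp(k2^{-q/16})$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a) take $p=2$ and $\gamma=1+1/k$. In case (b) take $\lambda=2$, $\gamma=1$, and let $p$ be conjugate to $p'=q/8$. Every gadget then satisfies, for every psd-valued $A$,
\begin{equation}\label{eq:smooth}
\E_s\Bigl[\Tr(\E_zA_{s,z})^p+\frac{2\lambda^2}{p-1}H_p(A_{s,\cdot})\Bigr]\le\gamma\,\E\Tr A^p .
\end{equation}
In case (a) this follows by applying the operator bounds entrywise, since $H_2$ is the variance in Frobenius norm. In case (b) it follows from \eqref{eq:super}, since $8/(p-1)\le q$.

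We construct psd block matrices $Y_0=Q,Y_1,\dots,Y_k$. The matrix $Y_i$ depends on the first $i$ pointers and the last $k-i$ inputs. Its blocks have order $r$ and are indexed by pairs of characters of $Z_1\times\dots\times Z_i$. We maintain that
\[
\sum_{\chi,\chi'}\lambda^{-(|\chi|+|\chi'|)/2}\chi(z)\overline{\chi'(z)}\,Y_i(\chi,\chi')
\]
is the mean of $Q$ over the first $i$ gadgets with symbols $z$.

Given $Y_{i-1}$, let $A_z$ be its mean over gadget $i$ with symbol $z\in Z_i$. Expand $A_z^{1/2}=\sum_\chi\chi(z)C_\chi$. Stack the matrices $\lambda^{|\chi|/2}C_\chi$ vertically into a matrix $C$, and put $Y_i=CC^*$. This preserves the invariant. The nonzero spectrum of $Y_i$ is that of $C^*C$. By Parseval, $C^*C=\bar A+(\lambda-1)S$ in the notation of Lemma~\ref{lem:step}. That lemma and \eqref{eq:smooth} give $\E\Tr Y_i^p\le\gamma\,\E\Tr Y_{i-1}^p$. So $Y=Y_k$ satisfies $\E_s\|Y\|_p\le\gamma^kR$, where $\|\cdot\|_p$ is the Schatten norm.

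Let $\hat B_s(\chi)$ be $\lambda^{-|\chi|/2}$ times block row $\chi$ of $Y^{1/2}$. Then $B_sB_s^*=Q_{s,z}$ and $\|\hat B_s(\chi)\|_F^2=\lambda^{-|\chi|}\Tr Y(\chi,\chi)$.

In case (a), use $\Tr Y(\chi,\chi)\le r\|Y\|_2$, the triangle inequality, and
\[
\sum_{|\chi|>D}\lambda^{-|\chi|/2}\le\sum_{j>D}\lambda^{-j/4}\le\lambda^{-D/4}
\]
for integer $D$. In case (b), H\"older's inequality gives
\[
\sum_{|\chi|>D}\|\hat B_s(\chi)\|_F^2\le\|Y\|_p\Bigl(r\sum_{|\chi|>D}2^{-p'|\chi|}\Bigr)^{1/p'}\le\|Y\|_p\Bigl(r\,2^{-p'D/2}(1+2^{-p'/2})^k\Bigr)^{1/p'}.\qedhere
\]
\end{proof}

Degree thresholds $D$ are integers throughout.

\section{Proof of Theorem~\ref{thm:size}}\label{sec:size}

We define a flow problem on an expander and encode it in \cfl. A small formulation will give a low-degree sum of squares for the flow problem, and we then show that none exists. We write $e(x)=\exp(2\pi\mathrm ix)$.

\subsection{A flow problem}

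Let $N$ be large and let $L\ge100\log N$ be even. Put
\[
V=2^L,\quad W=V^{11},\quad\varepsilon=V^{-1/4},\quad q=16\lceil\log N\rceil,\quad L'=\lceil L/q\rceil .
\]
Take a graph on $N$ vertices from Fact~\ref{fact:exp}. Orient its edge set $E$ and fix a root $u_0$. Each edge carries an integer flow $f_e\in[-W,W]$, and $\dv_uf$ is the net flow out of $u$. Each vertex has $L'$ {\em positive} and $L'$ {\em negative} bits. Let $z$ be the vector of all bits, and let $z_u^+$ and $z_u^-$ count the ones of each kind at $u$. Define
\[
\delta_u=[u=u_0]-\dv_uf-Vz_u^++2Vz_u^-,\qquad\val(f,z)=\sum_u(z_u^++|\delta_u|).
\]
Summing $\delta_u$ over $u$ shows that $\val\ge1$. Also $\val\le V^{12}$.

\begin{definition}
A {\em certificate of order $D$} is a function $G(f,z)$ with values in a Hilbert space that satisfies two conditions. It is a sum of functions that each depend on at most $D$ flow values and at most $DL$ bits. Moreover, for all $(f,z)$,
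\[
\bigl|\,\|G(f,z)\|^2-(\val(f,z)-\varepsilon)\bigr|\le V^{-3}.
\]
\end{definition}

\begin{proposition}\label{prop:lift}
There is a uniform system with $O(NL)$ facilities and $V^{O(1)}$ clients such that any formulation of size $r$ and gap at most $V^{1/4}$ yields a certificate of order $O(1+(\log r)/L)$.
\end{proposition}

\begin{proposition}\label{prop:degree}
Every certificate has order $\Omega(\sqrt{N/q})$.
\end{proposition}

Together these give $\log r=\Omega(L\sqrt{N/\log N})$ for large $N$. To deduce Theorem~\ref{thm:size}, let $L$ be the largest even integer below $c_1\log m$ and let $N=\lfloor c_2n/L\rfloor$. Choose $c_2$ so that there are at most $n$ facilities. Then choose $c_1$ so small that there are at most $m$ clients and $N$ is large; this uses $m\le2^n$. The condition $L\ge100\log N$ follows from $m\ge n^K$. Finally, $\log N=O(\log(2n/\log m))$.

\subsection{Construction of the instances}

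We first choose weights that hide the flow on an edge.

\begin{lemma}\label{lem:edge}
There are $b=O(L)$ positive integers $w_i\le V^{O(1)}$ and an integer $0\le\bar w\le\sum_iw_i$ with the following property. For each integer $|f|\le W$ there is a distribution $\mu_f$ on $\{\xi\in\{0,1\}^b:w\cdot\xi=\bar w+2f\}$. The expectations of any character of $\{0,1\}^b$ under two of these distributions differ by at most $V^{-53}$.
\end{lemma}

\begin{proof}
Let $W_0=V^{70}$, let $b'$ be a large constant times $L$, and put $\bar w=b'W_0+2W$. Let $P$ be the least power of two above $\bar w+2W$. Choose $w_1,\dots,w_{b'}$ independently from $\{1,\dots,W_0\}$, and append the weights $1,2,\dots,P/2$. Under $\mu_f$ the first $b'$ bits are uniform, and the others write $\bar w+2f-\sum_{i\le b'}w_i\xi_i$ in binary.

Expand a character of the appended bits in a Fourier series on $\mathbb Z_P$. The expectation of a character of all the bits then has the form
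\[
\sum_{j\in\mathbb Z_P}a_j\,e(2jf/P)\prod_{i\le b'}\frac{1\pm e(-jw_i/P)}2,
\]
where $|a_j|\le1$ and $a_j$ does not depend on $f$.

For $O(b')$ values of $j$, the number $2j/P$ is within $1/W_0$ of an integer. Their total contribution varies with $f$ by $O(b'W/W_0)\le V^{-54}$.

For any other $j$, summing a geometric series gives $\E\cos^2(2\pi jw_i/P)\le3/4$. Hence $\E\max_\pm|1\pm e(jw_i/P)|/2\le0.97$. For some choice of weights, these $j$ therefore contribute at most $P\cdot0.97^{b'}\le V^{-54}$, for all choices of signs simultaneously.
\end{proof}

Our instances place every facility and client at one of two points, called {\em near} and {\em far}, at distance $1/2$. Each vertex of the graph has a pool of clients and equally many {\em positions}. A solution maps the pool bijectively to the positions and wires each position to a {\em slot} of a facility. A {\em port} is a set of positions that are wired to the same facility. Its {\em status} is $1$ if that facility is near and $0$ otherwise.

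\medskip\noindent{\bf Edges.}
For each edge $e$ and each $i\le b$ there are facilities $(e,i,0)$ and $(e,i,1)$, with $w_i$ slots each. Each end of $e$ has a port of size $w_i$. A solution picks a bit $o_{e,i}$. It wires the port at the tail to $(e,i,o_{e,i})$ and the port at the head to the other facility. An instance picks a bit $s_{e,i}$ and makes exactly $(e,i,1-s_{e,i})$ near. The status at the tail is thus $o_{e,i}\oplus s_{e,i}$.

The {\em edge gadget} has pointer $s_e$ and symbol $f_e$, viewed in $\mathbb Z_{2W+1}$. It draws $o_e\oplus s_e$ from $\mu_{f_e}$. Its operators are convolutions, so by Lemma~\ref{lem:edge} the edge gadgets satisfy Lemma~\ref{lem:roots}(a) with $\lambda_2=V^{52}$.

\medskip\noindent{\bf Bits.}
Each bit $z_g$ of the flow problem gets $q$ ports $(g,i)$ at its vertex, and $2q$ facilities $(g,i,0),(g,i,1)$. Each port has size $2V$ if the bit is positive and $4V$ if it is negative, and each facility has that many slots. A solution picks bits $o_{g,i}$ and wires port $(g,i)$ to $(g,i,o_{g,i})$. An instance picks an index $i_g$ and a bit $s_g$, and makes only $(g,i_g,1-s_g)$ near. If the bit is positive, this facility has opening cost $1$. All other opening costs in the construction are $0$.

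\medskip\noindent{\bf Vertices.}
A vertex has at most $b_2=O(L)$ ports. Let $h=V^{O(1)}$ exceed their total size by at least $2$. Put
\[
\lambda_1=(N2^{b_2})^4,\qquad b_1=\lceil\log(16N\lambda_1^2)\rceil,\qquad M_0=16Nh\lambda_1^2 .
\]
The pool at $u$ consists of $1+b_1M_0$ rows of $2h$ clients, and the positions are arranged in the same way. A solution picks a bijection that maps rows to rows. An instance picks $h$ near clients in every row of the pool.

One row of positions is {\em live} and contains the ports. Its other positions are ordered. The first $h-\tau_u-2[u=u_0]$ of them are wired to a facility that is always near, and the rest to one that is always far. Here
\[
\tau_u=\bar w\cdot\mathrm{outdeg}(u)+\Bigl(\sum_iw_i-\bar w\Bigr)\mathrm{indeg}(u)+4VL' .
\]
The other rows form $b_1$ bundles of $M_0$ rows. In a row of bundle $i$, the first two positions are wired to facilities $(u,i,0)$ and $(u,i,1)$. The instance makes exactly one of these near. Of the remaining positions, $h-1$ go to another always near facility and $h-1$ to another always far one. Each facility of this paragraph has as many slots as there are positions wired to it.

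\medskip\noindent{\bf Capacities.}
Let $U$ be the largest number of slots of a facility, and give every facility capacity $U$. Each facility that does not belong to a positive bit receives private clients, enough to bring slots plus private clients to $U$. Private clients are located with their facility, and our solutions assign them to it. Our solutions open exactly the facilities that serve a client.

\medskip
There are $O(NL)$ facilities and $V^{O(1)}$ clients. The near facilities of cost $0$ that belong to edges and bits have $\sum_u\tau_u$ slots in total. It follows that the near clients outnumber the total capacity of the near facilities of cost $0$ by exactly $2$. So every instance has $\mathrm{OPT}\ge1$.

The {\em vertex gadget} at $u$ has as its pointer the near clients of the pool together with the vector $s\in\{0,1\}^{b_1}$ that names the near facilities $(u,i,\cdot)$. Its symbol is an arbitrary $0$-$1$ vector $\xi$ indexed by the ports at $u$. These data mark $h$ positions in each row. In a bundle we mark the positions wired to near facilities. In the live row we mark the ports on which $\xi$ is $1$, and then an initial segment of the other positions. The gadget draws the bijection uniformly among those that map the near clients onto the marked positions.

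\begin{lemma}
The vertex gadgets satisfy Lemma~\ref{lem:roots}(a) with $\lambda_1$.
\end{lemma}

\begin{proof}
For a random pointer and any fixed symbol, the bijection is uniform. So $\|T_\xi\|\le1$.

Let $A_d$ be the operator on functions of $h$-subsets of a row that exchanges $d$ random members for $d$ random nonmembers. These operators are commuting symmetric contractions. The eigenvalues of $A_1$ are $((h-j)^2-j)/h^2$ for $0\le j\le h$. On nonconstant eigenfunctions they have modulus at most $1-1/h$.

Suppose the live rows marked by $\xi$ and $\xi'$ differ by $d$ exchanges. Let $\varphi=(\varphi_s)$ be a function of the pointer. Expanding the square gives
\[
\|(T_\xi-T_{\xi'})^*\varphi\|^2=2\,\E_{s,s'}\langle\varphi_s,X_{s,s'}\varphi_{s'}\rangle .
\]
Here $X_{s,s'}$ is the average, over a random matching of client rows to position rows, of a tensor product. That product applies $I-A_d$ to the row matched to the live row. It applies $A_1$ to the rows matched into bundles $i$ with $s_i\ne s_i'$, and the identity elsewhere. In every case $\|X_{s,s'}\|\le2$.

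Let $s\ne s'$ and consider a product of joint eigenfunctions. Condition on the set of client rows that receive $I-A_d$ or $A_1$. It has more than $M_0$ members. Suppose $k$ of them carry a nonconstant factor. The live row is matched to one of these with probability at most $k/M_0$, and otherwise the eigenvalue is zero. So the conditional mean of the eigenvalue has modulus at most $2(k/M_0)(1-1/h)^{k-1}\le2h/M_0$. Hence
\[
\|T_\xi-T_{\xi'}\|^2\le4(2^{-b_1}+h/M_0)\le1/(2N\lambda_1^2).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lift}}

Write an instance as $\alpha=(\alpha_1,\alpha_2,\alpha_3,\sigma)$. The entries are the vertex pointers, the edge pointers, the indices $i_g$ and the bits $s_g$. They are chosen uniformly and independently. Write a solution as $\omega=(\omega_1,\omega_2,\omega_3)$, listing its choices at vertices, edges and bits.

Given $\alpha$ and $(f,z)$, draw $\omega$ as follows.
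\begin{itemize}
\item Draw $\omega_2$ from the edge gadgets with symbols $f$.
\item Draw $\omega_3$ from index gadgets with pointers $i_g$. Use the symbol $z_g\oplus s_g$ for a positive bit and $1\oplus z_g\oplus s_g$ for a negative bit.
\item These choices determine the status vector $\xi$ of all ports. Draw $\omega_1$ from the vertex gadgets with symbols $\xi$.
\end{itemize}
The ports of status $1$ at $u$ have total size $\tau_u+2(\dv_uf+Vz_u^+-2Vz_u^-)$. Hence exactly $2|\delta_u|$ clients of the pool at $u$ are sent to the other point. The number of open facilities of cost $1$ is $\sum_uz_u^+$. So $\omega$ always costs $\val(f,z)$.

Let $D=1+\lceil(\log r)/L\rceil$. Cost minus $\varepsilon$ is nonnegative on the formulation. By Fact~\ref{fact:factor} it equals $\Tr(P_\alpha Q_\omega)$, where $P_\alpha\preceq I$, and the order and the trace of $Q_\omega$ are at most $R=V^{O(D)}$. Thus
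\[
\val(f,z)-\varepsilon=\E\Tr(P_\alpha Q_\omega).
\]
We apply Lemma~\ref{lem:roots} three times. Each application writes this expectation as a squared $L^2$ norm, and we then discard a high-degree part of norm at most $V^{-11}$.

\medskip\noindent{\bf Vertices.}
For fixed $(\omega_2,\omega_3)$ apply part (a) to $Q$ as a function of $\omega_1$. Truncate the square root at degree $D_1=O(D)$, chosen so that $3R^2\lambda_1^{-D_1/2}\le V^{-22}$. The error bound applies because $\alpha_1$ is independent of $(\omega_2,\omega_3,\xi)$. What remains is $\sum_{I\in\mathcal I}\chi_I(\xi)B_I$. Here $\mathcal I$ consists of the sets of ports that lie at no more than $D_1$ vertices, so $|\mathcal I|=V^{O(D)}$.

The status of an edge port is $o_{e,i}\oplus s_{e,i}$ or its complement. The status of a bit port is determined by $\alpha$ and $z$. Therefore
\[
\chi_I(\xi)=a_I(\alpha,z)\,a'_I(\omega_2),
\]
where both factors are signs and $a_I$ depends on at most $2D_1L'$ bits of $z$. Stack the matrices $a'_IB_I$ vertically and multiply the result by its adjoint. This gives a psd matrix $Q'$ of order $V^{O(D)}$ that depends only on $(\alpha_1,\omega_2,\omega_3)$. By Parseval its trace is at most $R$. The truncated expectation is $\E\Tr(P_\alpha JQ'J^*)$, where $J$ is the block row $(a_I\cdot\mathrm{Id})_{I\in\mathcal I}$.

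\medskip\noindent{\bf Edges.}
For fixed $(\alpha_1,\omega_3)$ apply part (a) to $Q'$ as a function of $\omega_2$. Since $\|J\|^2=|\mathcal I|=V^{O(D)}$,truncation at a suitable degree $D_2=O(D)$ has error at most $V^{-11}$. The remaining characters form a set $\Theta$ of size $V^{O(D)}$. Stack their coefficients as before. This gives a psd matrix $Q''$ of order $V^{O(D)}$ and trace at most $R$ that depends only on $(\alpha_1,\alpha_2,\omega_3)$. The truncated expectation is $\E\Tr(P_\alpha JJ'Q''J'^*J^*)$, where $J'=(\chi(f)\cdot\mathrm{Id})_{\chi\in\Theta}$.

\medskip\noindent{\bf Bits.}
For fixed $(\alpha_1,\alpha_2)$ apply part (b) to $Q''$ as a function of $\omega_3$. Because of the shift $\sigma$, the symbols are uniform and independent of $(\alpha_1,\alpha_2,\alpha_3)$ for every $z$. There are $k=2NL'$ gadgets, so $\exp(k2^{-q/16})\le\exp(2L')$. Since $\|JJ'\|^2=V^{O(D)}$, truncation at a suitable degree $D_3=O(DL)$ has error at most $V^{-11}$. Call the truncated square root $B''$.

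\medskip
Let $G(f,z)$ be the function $\alpha\mapsto P_\alpha^{1/2}JJ'B''$, with its $L^2$ Frobenius norm. Each of its terms depends on at most $D_2$ flow values and $2D_1L'+D_3=O(DL)$ bits. Its norm is within $3V^{-11}$ of $\sqrt{\val-\varepsilon}\le V^6$. So $G$ is a certificate of order $O(D)$. This proves Proposition~\ref{prop:lift}.

\subsection{Proof of Proposition~\ref{prop:degree}}

Put $R_0=\lfloor N/(8q)\rfloor$. Suppose $G$ is a certificate of order $D\le c\sqrt{R_0}$, where $c$ is a small constant. We first eliminate the flows. We then evaluate the result at a fractional point where the cost is zero.

Give each vertex $j+1$ auxiliary bits of {\em class} $j$, for $0\le j<L$. The positive bits form class $L$ and the negative bits form class $L+1$. For an assignment $\beta$ of all the bits, let $n_{u,j}$ count the ones of class $j$ at $u$. Put $n_j=\sum_un_{u,j}$ and
\[
\kappa_u=[u=u_0]-\sum_{j=0}^{L+1}(-2)^jn_{u,j},\qquad \val(\beta)=n_L+\sum_u\Bigl|\sum_{j<L}(-2)^jn_{u,j}\Bigr| .
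\]
Since $L$ is even, $\dv f=\kappa$ implies $\val(f,z)=\val(\beta)$. Also $\|\kappa\|_1\le V^2$. Call $\beta$ {\em balanced} if $\sum_j(-2)^jn_j=1$, that is, if $\sum_u\kappa_u=0$.

\begin{lemma}\label{lem:elim}
There is a polynomial $\Psi(\beta)$ with coefficients in a Hilbert space, of degree $O(D(j+1))$ in class $j$, such that $|\,\|\Psi(\beta)\|^2-(\val(\beta)-\varepsilon)|\le V^{-2}$ for every balanced $\beta$.
\end{lemma}

\begin{proof}
Extend $G$ periodically in $f$, with period $2W+1$, and expand it as $\sum_\theta e(\theta\cdot f)G_\theta(z)$. Each frequency $\theta\in[0,1)^E$ has at most $D$ nonzero entries, and there are at most $V^{13D}$ frequencies. Each $G_\theta$ has degree at most $DL$ and norm at most $V^7$.

Fix a spanning tree, and let $C_e$ be the fundamental cycle of a non-tree edge $e$. For balanced $\beta$, let $f^\kappa$ be the flow on the tree with divergence $\kappa$. Let $\phi^\theta$ be the potential that vanishes at $u_0$ and drops by $\theta_e$ along each tree edge $e$. Then $\theta\cdot f^\kappa=\phi^\theta\cdot\kappa$. On a non-tree edge, the drop of $\phi^\theta$ is $\theta_e-\theta\cdot C_e$.

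Let $\eta=V^{-4}$. Let $\hat\psi$ be the tent function on $\mathbb R/\mathbb Z$ with support $[-\eta,\eta]$ and $L^2$ norm one. Its Fourier coefficients are $\psi(t)=\sqrt{3\eta/2}\,(\sin(\pi\eta t)/\pi\eta t)^2$. Draw integers $t_e$ independently with probabilities $\psi(t_e)^2$, and put $f=f^\kappa+\sum_et_eC_e$.

We have $\Pr[|t_e|>V^{10}]\le V^{-18}$. So all flows lie in $[-W,W]$, except with probability $V^{-17}$. Since $\|G\|^2\le2V^{12}$ everywhere, $\E\|G(f,z)\|^2$ is within $2V^{-3}$ of $\val(\beta)-\varepsilon$. By Parseval,
\begin{equation}\label{eq:parseval}
\E\|G(f,z)\|^2=\int\Bigl\|\sum_\theta\prod_e\hat\psi(\zeta_e-\theta\cdot C_e)\;e(\phi^\theta\cdot\kappa)\,G_\theta(z)\Bigr\|^2d\zeta .
\end{equation}

For each $\zeta$, let $\theta_0$ be the first frequency, in a fixed order, whose weight in the sum is nonzero. Multiply the sum by $e(-\phi^{\theta_0}\cdot\kappa)$, which leaves its norm unchanged. Let $\theta$ be any frequency of nonzero weight and put $\phi=\phi^\theta-\phi^{\theta_0}$. On every edge outside the supports of $\theta$ and $\theta_0$, the drop of $\phi$ is within $2\eta$ of an integer.

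Delete these at most $2D$ edges. By Fact~\ref{fact:exp}, one component contains all vertices outside a set $S$ of size at most $4K_0D$. On that component, $\phi_u\equiv a+\rho_u\pmod1$ for a constant $a$ and numbers $|\rho_u|\le2\eta N$. The vector $\kappa$ is integral and sums to zero, so
\[
e(\phi\cdot\kappa)=e\Bigl(\sum_{u\in S}(\phi_u-a)\kappa_u\Bigr)\;e\Bigl(\sum_{u\notin S}\rho_u\kappa_u\Bigr).
\]
The first factor depends on $O(D(j+1))$ bits of class $j$. The exponent of the second factor is affine in $\beta$ and has modulus at most $4\pi\eta NV^2\le1/V$. Replace the second factor by its Taylor polynomial of degree $13D+20$.

Let $\Psi(\beta)$ be the resulting function of $\zeta$. It has the required degrees. In $L^2$ norm it differs from the rephased sum in \eqref{eq:parseval} by at most $V^{13D}V^7V^{-13D-20}=V^{-13}$.
\end{proof}

For class counts $\mathbf n=(n_0,\dots,n_{L+1})$, take $\beta$ uniform with these counts and define
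\[
\Gamma(\mathbf n)=\E\val(\beta)-\varepsilon,\qquad
\Phi(\mathbf n)=\E_{\text{classes }0,\dots,L}\,\bigl\|\E_{\text{class }L+1}\Psi(\beta)\bigr\|^2 .
\]
By symmetrization, both are polynomials of degree $O(D(j+1))$ in $n_j$. At balanced integer counts, Jensen's inequality and Lemma~\ref{lem:elim} give
\begin{equation}\label{eq:real}
|\Gamma-\Phi|\le\E\val+V^{-2},\qquad\text{and}\qquad|\Gamma-\Phi|\le V^{-2}\ \text{ if }n_{L+1}=0 .
\end{equation}
Now let $n_0=\dots=n_L=0$ and let $n_{L+1}$ be any real number. Then $\Gamma=-\varepsilon$. Also $\Phi$ is the squared norm of a vector-valued polynomial in $n_{L+1}$, so $\Phi\ge0$. Hence
\begin{equation}\label{eq:fake}
(\Gamma-\Phi)(0,\dots,0,n_{L+1})\le-\varepsilon .
\end{equation}

We show that \eqref{eq:real} and \eqref{eq:fake} are incompatible. Parametrize the balanced counts by $v=(v_0,\dots,v_L)$:
\[
n_0=1+2v_0,\qquad n_j=v_{j-1}+2v_j\quad(1\le j\le L),\qquad n_{L+1}=v_L .
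\]
Put $R_j=(j+1)R_0$. For integers $0\le v_j\le R_j$ no count exceeds the size of its class, so \eqref{eq:real} applies. At the point $v_j^*=(-1/2)^{j+1}$ we have $n_0=\dots=n_L=0$, so \eqref{eq:fake} applies.

The polynomial $\Gamma-\Phi$ has degree $O(D(j+1))\le R_j$ in $v_j$. Apply Lemma~\ref{lem:interp} in each coordinate. For small $c$, it gives signed measures $\nu_j$ on $\{0,\dots,R_j\}$ with
\[
\|\nu_j\|_1\le\exp\bigl(O(1+c^2(j+1))\bigr)=O(2^{j/4}).
\]
Let $\mu_j$ be the unit mass at $0$ plus $v_j^*\nu_j$. The value of $\Gamma-\Phi$ at $v^*$ is its integral against $\mu_0\otimes\dots\otimes\mu_L$. Moreover,
\[
\prod_j\|\mu_j\|_1\le\prod_j\bigl(1+O(2^{-3j/4})\bigr)=O(1),\qquad\sum_{v_j}|\mu_j(v_j)|\,v_j=O(2^{-3j/4}R_j).
\]

Split $\mu_L$ into its two parts. The unit mass sees only points with $n_{L+1}=0$, so it contributes $O(V^{-2})$. The other part has total variation $O(V^{-3/4})$. On the integer box,
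\[
\E\val\le n_L+\sum_{j<L}2^jn_j\le1+3R_L+\sum_{j<L}2^{j+2}v_j .
\]
The second part therefore contributes at most
\[
O(V^{-3/4})\Bigl(R_L+\sum_{j<L}2^{j/4}R_j\Bigr)=O(V^{-1/2}NL).
\]
Since $N\le V^{1/100}$, we get $|(\Gamma-\Phi)(v^*)|<V^{-1/4}=\varepsilon$, which contradicts \eqref{eq:fake}. This proves Proposition~\ref{prop:degree} and completes the proof of Theorem~\ref{thm:size}.

\section{Discussion}\label{sec:disc}

The mixed LS$_+$ procedure needs $\Omega(n)$ rounds to reach a bounded gap \cite{KM}. Theorem~\ref{thm:upper} shows that this linear barrier does not extend to the Lasserre hierarchy when the number of clients is subexponential. The constant $9.1$ is inherited from \cite{Kao}. Any better analysis of that relaxation improves it as well.

We conjecture that the optimal size is $\exp(\Theta(\sqrt{n\log m}))$ in the whole range of Theorem~\ref{thm:size}. Our two bounds give this when $m=2^{\Theta(n)}$. Otherwise they differ by a factor of at most $O(\sqrt{\log n})$ in the exponent. The only source of this loss is the size $q=\Theta(\log N)$ of the index gadgets, which we use to absorb the factor $\exp(k2^{-q/16})$ in Lemma~\ref{lem:roots}(b). A version of that lemma without this factor, for constant $q$, would prove the conjecture.

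Our lower bounds concern relaxations whose feasible region is fixed before the costs are known. They do not restrict algorithms that generate constraints from the costs. We have also not treated lower-bounded facility location, where the corresponding questions remain open.

\end{document}
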